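\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Hales--Jewett property of solvable groups]{A short proof of the Hales--Jewett property\\ of finite solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kanellopoulos and Karamanlis proved a Hales--Jewett theorem for actions of finite solvable groups in which the number of variable positions is prescribed and does not depend on the number of colours. We give a short, self-contained proof based on a cancellation identity that holds in every group. The proof also lowers the number of variable positions: for a cyclic group of order $p$ it gives the optimal value $p$ in place of $p^{p-1}$. A separate supplement shows that if the prescribed value is given up, solvability is unnecessary.
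\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $G$ act on a finite nonempty set $X$. Let $X^*$ be the set of finite words over $X$, including the empty word $\varnothing$, and write $[r]=\{1,\dots,r\}$. A list is \emph{uniform on} a subgroup $H\le G$ if it consists of the elements of $H$, each occurring the same positive number of times. A \emph{uniform $G$-variable word of degree $m$} is a word
\[
W=w_0\,v_{g_1}\,w_1\cdots v_{g_m}\,w_m ,
\]
where $w_0,\dots,w_m\in X^*$, the $v_g$ are variable symbols, and $(g_1,\dots,g_m)$ is uniform on $G$. For $x\in X$, the word $W(x)\in X^*$ is obtained by replacing each $v_g$ by the letter $gx$.

Call $m$ \emph{admissible} if for every $r$ there is an $N$ with the following property. For every $r$-colouring of $X^N$ there is a uniform $G$-variable word $W$ of length $N$ and degree $m$ such that $\{W(gx):g\in G\}$ is monochromatic for each $x\in X$.

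Until Section~\ref{sec:all}, $G$ is solvable, and we fix any series
\[
\{1\}=G_0\lhd G_1\lhd\dots\lhd G_n=G
\]
with $G_i/G_{i-1}$ cyclic of order $p_i$. The associated \emph{HJ-degree} is
$d=\prod_{i=1}^n p_i^{(p_i-1)[G:G_i]}$.

\begin{theorem}[Kanellopoulos and Karamanlis \cite{KK}]\label{thm:KK}
If $G$ has $q$ orbits on $X$, then $d^{\,q}$ is admissible. In particular, $d$ is admissible for the action of $G$ on itself by left multiplication.
\end{theorem}

These two assertions are the two main theorems of \cite{KK}. They prove the solvable case of a conjecture of Leader, Russell and Walters \cite[Conjecture~C]{LRW}. They also imply the theorem of K\v{r}\'\i\v{z} \cite{Kriz} that a finite Euclidean set with a transitive solvable group of isometries is Ramsey.

\subsection*{Previous work}
The only earlier proof of Theorem~\ref{thm:KK} that I know is the one in \cite{KK}, which develops K\v{r}\'\i\v{z}'s argument. It uses a Ramsey lemma for shift graphs and a variant of Shelah's lemma. It then makes three separate constructions with auxiliary colourings: for cyclic groups, for several orbits, and for group extensions. The cyclic construction adds one power of the generator at a time, and each step multiplies the degree by the order of the group.

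P\'alv\"olgyi \cite{P1} proved a dense variant by combining K\v{r}\'\i\v{z}'s argument with the $\mathbb Z_p$-Tucker lemma. In that variant the degree may depend on $r$. Ivan, Leader and Walters \cite{ILW} showed that blocks of size two suffice for the template $123$ in the block sets conjecture, which gives degree $6$ for the cyclic group of order $3$. P\'alv\"olgyi \cite{P2} has announced a proof, found by ChatGPT, that all transitive sets are Ramsey, and OpenAI \cite{OAI} has announced a characterization of Ramsey sets (see \cite{Sag} for the statement). These last two statements are geometric and do not prescribe a degree.

\subsection*{What is new}
We prove the following strengthening of Theorem~\ref{thm:KK}.

\begin{theorem}\label{thm:main}
Let $q_i$ be the number of orbits of $G_i$ on $X$, and put $D=\prod_{i=1}^n p_i^{\,q_i}$. Then every positive multiple of $D$ is admissible.
\end{theorem}

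\begin{proof}[Deduction of Theorem~\ref{thm:KK}]
Each $G$-orbit splits into at most $[G:G_i]$ orbits of $G_i$. So $q_i\le q(p_i-1)[G:G_i]$ whenever $p_i>1$, and hence $D$ divides $d^{\,q}$.
\end{proof}

For a cyclic group of any order $p$ acting on itself, the one-step series gives $D=p$. This is optimal, since a uniform word contains all $p$ variables. For $S_3$ acting on itself, $D=18$ while $d=162$.

The new idea is the identity in Lemma~\ref{lem:identity}. It handles all cyclic shifts at once, provided that letters can be inverted. One formula built from it then replaces all three constructions of \cite{KK}, and no colouring appears in that part of the proof. The colouring is dealt with once, in Lemma~\ref{lem:transfer}, which says that we may treat letters as elements of a group. We use no Ramsey theorem, no Shelah-type lemma and no recursion on the number of colours. The only results we quote are Tychonoff's theorem and Zorn's lemma. The price is that we get no explicit bound on $N$. Theorem~\ref{thm:KK} asserts none, but one can be extracted from \cite{KK}.

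The plan of climbing the series and treating one orbit at a time comes from \cite{Kriz,KK}. Lemma~\ref{lem:transfer} is a routine use of Ellis's enveloping semigroup and a minimal idempotent \cite{Ellis,HS}, a technique applied to words in \cite{FK,BBH}. I understand that \cite{OAI}, which I have not consulted directly, makes a related passage from group identities to colourings. I claim no novelty for this technique, and prove what is needed in full.

Sections~\ref{sec:algebra} and~\ref{sec:transfer} contain the whole proof of Theorem~\ref{thm:main}. Section~\ref{sec:all} is a supplement on arbitrary finite groups.

\section{The identity and invariant products}\label{sec:algebra}

Products are taken from left to right in increasing order of the index.

\begin{lemma}\label{lem:identity}
Let $(a_j)_{j\in\mathbb Z}$ be elements of a group with $a_{j+p}=a_j$ for all $j$. Then
\[
\prod_{i=0}^{p-1} a_{s+i}\,a_{p-1-i}^{-1}=1\qquad\text{for } 0\le s<p .
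\]
\end{lemma}

\begin{proof}
Splitting the product after its first $p-s$ pairs gives
\[
\bigl(a_s a_{p-1}^{-1}\;a_{s+1}a_{p-2}^{-1}\cdots a_{p-1}a_s^{-1}\bigr)
\bigl(a_0a_{s-1}^{-1}\;a_1a_{s-2}^{-1}\cdots a_{s-1}a_0^{-1}\bigr),
\]
where the second bracket is empty if $s=0$. Each bracket has an even number of factors, and its $k$th factor from the left is the inverse of its $k$th factor from the right. So each bracket cancels from the middle outwards.
\end{proof}

For example, $x\,c^{-1}\,y\,b^{-1}\,z\,a^{-1}=1$ whenever $(x,y,z)$ is a cyclic shift of $(a,b,c)$.

Let $\Gamma$ be any group and $f:X\to\Gamma$ any map. An \emph{$f$-product with labels} $g_1,\dots,g_m\in G$ is a map $F:X\to\Gamma$ of the form
\begin{equation}\label{eq:product}
F(x)=u_0\,f(g_1x)\,u_1\cdots f(g_mx)\,u_m ,
\end{equation}
where $u_0,\dots,u_m\in\Gamma$ are constants. A map on $X$ is \emph{$H$-invariant} if it is constant on each $H$-orbit.

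\begin{lemma}\label{lem:invariant}
For every group $\Gamma$ and every $f:X\to\Gamma$ there is a $G$-invariant $f$-product whose list of labels has length $D$ and is uniform on $G$.
\end{lemma}

\begin{proof}
We use induction on $n$. If $n=0$, take $f$ itself. Otherwise put $H=G_{n-1}$ and $p=p_n$, and let $\tau H$ generate $G/H$. For an $H$-invariant $f$-product $F$ and a point $y\in X$, define
\[
(T_yF)(x)=\prod_{i=0}^{p-1}F(\tau^i x)\,F(\tau^{p-1-i}y)^{-1}.
\]
The inverted factors do not depend on $x$. This operation has four properties.
\begin{enumerate}
\item[(a)] If $F$ has labels $g_j$, then $T_yF$ is an $f$-product with the $p$ times as many labels $g_j\tau^i$, where $0\le i<p$. If the old list is uniform on $H$, the new one is uniform on $G$, because the cosets $H\tau^i$ partition $G$. If the old list is uniform on $G$, so is the new one.
\item[(b)] $T_yF$ is $H$-invariant. Indeed, $\tau^iH=H\tau^i$, so $F(\tau^ihx)=F(\tau^ix)$ for all $h\in H$.
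\item[(c)] $T_yF=1$ on the orbit $Gy$. Indeed, $a_j=F(\tau^jy)$ satisfies $a_{j+p}=a_j$ because $\tau^p\in H$. So Lemma~\ref{lem:identity} gives $(T_yF)(\tau^sy)=1$ for $0\le s<p$. Every point of $Gy$ lies in one of the sets $H\tau^sy$, so the claim follows from (b).
\item[(d)] If $F$ is constant on some $G$-orbit, then so is $T_yF$, since each of its factors is.
\end{enumerate}
Start with the $H$-invariant $f$-product given by the induction hypothesis for $H$. Apply $T_y$ successively, for one point $y$ from each of the $q_n\ge1$ orbits of $G$; this is possible by (b). By (c) and (d) the result is $G$-invariant. By (a) its list of labels is uniform on $G$ and has length $p^{\,q_n}\prod_{i<n}p_i^{\,q_i}=D$.
\end{proof}

\section{From groups to colourings}\label{sec:transfer}

\begin{lemma}\label{lem:transfer}
For every colouring $c:X^*\to[r]$ there are a group $\Gamma$ and maps $f:X\to\Gamma$ and $\chi:\Gamma\to[r]$ with the following property. For any $m\ge1$ and $u_0,\dots,u_m\in\Gamma$ there are words $w_0,\dots,w_m\in X^*$ such that
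\[
c(w_0x_1w_1\cdots x_mw_m)=\chi\bigl(u_0f(x_1)u_1\cdots f(x_m)u_m\bigr)
\quad\text{for all }x_1,\dots,x_m\in X .
\]
\end{lemma}

\begin{proof}
The first two paragraphs are textbook material, included for completeness.

\smallskip
\emph{A compact semigroup.} Let $\Omega=[r]^{X^*}$ be the compact space of all $r$-colourings of $X^*$. Regard a word $w$ as the continuous map $\Omega\to\Omega$ given by $(w\gamma)(v)=\gamma(vw)$. Concatenation of words then corresponds to composition of maps. Let $S$ be the closure of the set of words in the compact Hausdorff product space $\Omega^\Omega$. In the product topology,
\begin{equation}\label{eq:cont}
s\mapsto wst\ \text{ is continuous, for every word $w$ and every $t\in\Omega^\Omega$.}
\end{equation}
Taking closures gives first $wS\subseteq S$ for each word $w$, and then $St\subseteq S$ for each $t\in S$. So $S$ is a semigroup. The map $\chi:S\to[r]$ defined by $\chi(s)=(sc)(\varnothing)$ is continuous, and $\chi(w)=c(w)$ for every word $w$.

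\smallskip
\emph{A group inside it.} By compactness and Zorn's lemma, there is a minimal nonempty closed set $L\subseteq S$ with $SL\subseteq L$, and a minimal nonempty closed subsemigroup $M\subseteq L$. Fix $e\in M$. The set $Me$ is a closed subsemigroup of $M$, so $Me=M$. Hence the closed subsemigroup $\{t\in M:te=e\}$ is nonempty, so it too equals $M$. Thus $ee=e$, and $\Gamma=eSe\subseteq L$ is a monoid with identity $e$. For $a\in\Gamma$, the set $Sa\subseteq L$ is closed, so $Sa=L$ by minimality. Choose $s\in S$ with $sa=e$; then $(ese)a=esa=e$. So every element of $\Gamma$ has a left inverse, and $\Gamma$ is a group.

\smallskip
\emph{Back to words.} Put $f(x)=exe$. Since $eu_j=u_je=u_j$, we have
\[
u_0f(x_1)u_1\cdots f(x_m)u_m=u_0x_1u_1\cdots x_mu_m .
\]
We replace $u_0,\dots,u_m$ on the right by words, from left to right, without changing the value of $\chi$ for any $(x_1,\dots,x_m)$. Suppose that $w_0,\dots,w_{j-1}$ have been chosen. By \eqref{eq:cont}, the finitely many maps
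\[
s\mapsto\chi\bigl((w_0x_1\cdots w_{j-1}x_j)\;s\;(x_{j+1}u_{j+1}\cdots x_mu_m)\bigr),
\qquad (x_1,\dots,x_m)\in X^m,
\]
from $S$ to $[r]$ are continuous. So they are all constant on some neighbourhood of $u_j$. The words are dense in $S$, and we take $w_j$ to be any word in this neighbourhood. After the last replacement the argument of $\chi$ is a word, and on words $\chi$ agrees with $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $m=kD$ is not admissible. Then for some $r$ and every $N\ge1$ there is a colouring $c_N:X^N\to[r]$ for which no suitable variable word exists. Let $c:X^*\to[r]$ agree with $c_N$ on each $X^N$, and take $\Gamma,f,\chi$ from Lemma~\ref{lem:transfer}.

Let $F$ be the pointwise $k$th power of the $f$-product from Lemma~\ref{lem:invariant}. Then $F$ is $G$-invariant and has the form \eqref{eq:product}, with $(g_1,\dots,g_m)$ uniform on $G$. Lemma~\ref{lem:transfer} turns its constants $u_0,\dots,u_m$ into words $w_0,\dots,w_m$. The uniform $G$-variable word $W=w_0v_{g_1}w_1\cdots v_{g_m}w_m$ has degree $m$, and taking $x_j=g_jx$ in that lemma gives
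\[
c(W(x))=\chi(F(x))\qquad\text{for all }x\in X.
\]
So $c(W(x))$ is constant on each $G$-orbit. This contradicts the choice of $c_N$, where $N$ is the length of $W$.
\end{proof}

This completes the proof of Theorems~\ref{thm:KK} and~\ref{thm:main}.

\section{Supplement: arbitrary finite groups}\label{sec:all}

Solvability was used only to construct the product in Lemma~\ref{lem:invariant}. If we do not insist on the value $D$, it can be dropped.

\begin{theorem}\label{thm:all}
Every action of a finite group $G$ on a finite nonempty set $X$ has an admissible degree.
\end{theorem}

The case $X=G$ proves \cite[Conjecture~C]{LRW}, with a degree independent of $r$, and answers the questions at the end of \cite{KK}. I have not seen the argument announced in \cite{P2}, which may overlap with this section, so I make no claim of priority for Theorem~\ref{thm:all}.

A \emph{positive polynomial} over a group $\Gamma$ is an expression $u_0z_{i_1}u_1\cdots z_{i_m}u_m$ with $m\ge1$, where the $u_j\in\Gamma$ are constants and the $z_i$ are variables. Substituting positive polynomials for the variables gives another positive polynomial.

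\begin{lemma}\label{lem:symmetric}
For every $k\ge1$ and every finite $A\subseteq\Gamma$, some positive polynomial $P(z_1,\dots,z_k)$ is a symmetric function on $A^k$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$ take $z_1$. For $k\ge2$, consider the tuples $\Psi=(\Psi_1,\dots,\Psi_k)$ of positive polynomials for which the map $\Psi:A^k\to\Gamma^k$ commutes with all permutations of the coordinates. The tuple $(z_1,\dots,z_k)$ is one. Choose such a $\Psi$ with the largest number of \emph{coincidences}, meaning triples $(z,i,j)\in A^k\times[k]^2$ with $\Psi_i(z)=\Psi_j(z)$. If every triple is a coincidence, then $P=\Psi_1$ is symmetric on $A^k$.

Otherwise, permuting coordinates, we find $a=(a_1,\dots,a_k)\in\Psi(A^k)$ with $a_1\ne a_2$. Choose a finite $B\subseteq\Gamma$ with $\Psi(A^k)\subseteq B^k$. By induction there is a positive polynomial $Q$ that is symmetric on $B^{k-1}$. Put $R(t)=Q(t,a_3,\dots,a_k)$, and define positive polynomials
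\[
\Phi_i(b_1,\dots,b_k)=R(b_i)\,R(a_1)^{-1}\,Q(b_1,\dots,b_{i-1},b_{i+1},\dots,b_k),\qquad i\in[k].
\]
By the symmetry of $Q$, the map $\Phi=(\Phi_1,\dots,\Phi_k)$ commutes with coordinate permutations on $B^k$. In particular, for $b\in B^k$, the equality $b_i=b_j$ implies $\Phi_i(b)=\Phi_j(b)$. Moreover,
\[
\Phi_1(a)=R(a_1)R(a_1)^{-1}R(a_2)=R(a_2)R(a_1)^{-1}R(a_1)=\Phi_2(a).
\]
So $\Phi\circ\Psi$ is one of the tuples under consideration, and it has all the coincidences of $\Psi$ and at least one more. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Write $G=\{h_1,\dots,h_k\}$, and apply Lemma~\ref{lem:symmetric} in the free group on $X$, with $A=X$. The map $F_0(x)=P(h_1x,\dots,h_kx)$ is $G$-invariant, because replacing $x$ by $gx$ permutes the arguments of $P$. Hence $F(x)=\prod_{i=1}^kF_0(h_ix)$ is $G$-invariant. It has the form \eqref{eq:product}, with $f$ the inclusion of $X$ in the free group. Its list of labels is uniform on $G$, since each label $h$ of $F_0$ contributes $hh_1,\dots,hh_k$. Let $D'$ be the length of this list.

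Every map from $X$ to a group extends to a homomorphism on the free group. Applying this homomorphism to $F$ shows that Lemma~\ref{lem:invariant} holds for $G$ with $D'$ in place of $D$. The proof of Theorem~\ref{thm:main} now shows that $D'$ is admissible.
\end{proof}

\end{document}
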